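# Uniqueness of the infinite volume Gibbs state and triviality of the metastates of the large-$N$ random field $O(N)$ model in dimensions $d\le 4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mean-field spherical models in a random external field have explicit non-trivial metastates. For their short-range counterpart, the random field $O(N)$ model on $\mathbb Z^d$, Imry and Ma predicted that the field destroys long-range order when $d\le4$. Uniqueness of the Gibbs state and exponential decay of correlations have remained open at weak disorder and low temperature. We prove both when the number of components is large. For $d\in\{2,3,4\}$, every field strength $\varepsilon>0$ and all $N\ge N_0(d,\varepsilon)$, the Gibbs state is almost surely unique at every positive temperature, and the influence of arbitrary boundary conditions decays exponentially. The ground state is also unique. The threshold $N_0$ does not depend on the temperature. The couplings may have arbitrary signs, so vector spin glasses in a random field are included. Consequently there is no chaotic size dependence, and the Aizenman–Wehr and Newman–Stein metastates are trivial.

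## 1 Introduction

The finite volume Gibbs states of a disordered system need not converge as the volume grows. The metastates of Aizenman and Wehr [AW] and Newman and Stein [NS] describe the statistics of this chaotic size dependence. They have been computed for the random field Curie–Weiss model [Kü], for the random field mean-field spherical model [Ko], and for its vector-valued version [KK]. In these models the field selects a pure state at random. Much less is known about continuous spins with short-range interactions. The basic example is the random field $O(N)$ model, whose formal $N\to\infty$ limit is the lattice spherical model in a random field.

Imry and Ma [IM] predicted that an isotropic random field of any strength destroys the long-range order of this model when $d\le4$. Aizenman and Wehr [AW] proved that the spatially averaged magnetization vanishes. Dario, Harel and Peled [DHP] bounded the effect of the boundary on this average, in a box of side $L$, by a negative power of $L$ for $d=2,3$ and of $\log\log L$ for $d=4$. These results leave open whether the Gibbs state is unique and how fast local observables forget the boundary.

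For the planar random field Ising model, both questions have been answered using monotonicity [DX, AHP]. The corresponding problem for continuous spins in dimensions $2\le d\le4$ is raised in [AP, Section 7] and [AHP, Section 7]. No monotonicity is available there, and the answer is expected to depend on $N$. For $N=2$ and $d=3$ a quasi-long-range ordered phase is predicted [GL], while renormalization group calculations predict no such phase for $N\ge3$ [TT].

In this paper we answer both questions for large $N$. The spins have unit length, the nearest neighbour couplings are arbitrary numbers in $[-1,1]$, and the field is an isotropic Gaussian vector with $\mathbb E|h_x|^2=\varepsilon^2$. Our main result, Theorem 2.3.6, states that for $d\le4$, $\varepsilon>0$ and $N\ge N_0(d,\varepsilon)$, at every inverse temperature $\beta$,
$$
\mathbb E\sup_{\tau,\tau'}\big\|\mu_\Lambda^{\tau}-\mu_\Lambda^{\tau'}\big\|_S\le 6|S|\,e^{-\operatorname{dist}(S,\Lambda^c)/\xi},\qquad \xi=\xi(N,\beta)<\infty .
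$$
The norm is the total variation distance of the marginals on $S$. The field may be arbitrarily weak compared with the couplings. For $d=3,4$ the ferromagnet without a field has long-range order at low temperature [FSS], and the theorem shows that the field removes this phase entirely. The threshold $N_0$ depends on $\varepsilon$. We do not treat a fixed $N$ as $\varepsilon\to0$, nor small values of $N$.

The mechanism comes from the spherical constraint. The Lagrange multipliers of the constraints $|\sigma_x|=1$ define a discrete Schrödinger operator. We show that linear independence of the fields in a box forces this operator to have a spectral gap when $d\le4$. For fixed $N$, however, this independence fails in rare regions of every size. At very low temperature these regions can respond strongly to their surroundings. We control the responses of all of them at once by a bound on determinants of the ground state susceptibility. This is what makes $N_0$ independent of the temperature.

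### 1.1 Related works

The large-$N$ connection with the spherical model goes back to Stanley [St], and the random field spherical model to [LT]. The closest rigorous result without disorder is Kupiainen's mass gap for large $N$ at temperatures above the spherical critical temperature [Ku]. Langevin dynamics at large $N$ is studied in [SSZZ, YZ]. Exponential decay in the planar model without a field was recently proved for all $N\ge3$ [OA, DHY]. Vector spin glasses in a random field are studied in the physics literature in [SY, Mo].

We borrow several ideas. The positivity of the multiplier operator at a minimizer of deficient rank is the optimality certificate of semidefinite programming [BM]. Our weighted estimates are of Combes–Thomas type [CT]. The determinant bound is a nonlinear analogue of the Wegner and Minami estimates [We, Mi], and we combine it with fractional moments [AM] and an induction on scales in the style of [FS]. The last step is a variant of disagreement percolation [vdBM]. The versions that we need are proved below.

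### 1.2 Reading guide

Section 2 contains the statements and explains their roles. Results for a fixed field are in Section 2.2, and results for the random field are in Section 2.3. The proofs are in Section 3. The appendix contains three elementary lemmas that are used throughout.

## 2 Main results

### 2.1 Preliminaries

Fix $d\in\{2,3,4\}$ and $\varepsilon>0$. On $\mathbb Z^d$, $|x|$ is the supremum norm, $\operatorname{dist}$ is the associated distance, and $B(x,L)=\{y:|y-x|\le L\}$. The set $\partial D$ consists of the nearest neighbours of $D$ outside $D$. On $\mathbb R^N$, $|\cdot|$ is the Euclidean norm. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $\ell^2$ inner product and norm.

A configuration is an element $\sigma$ of $(\mathbb S^{N-1})^{\mathbb Z^d}$. The couplings $J_{xy}=J_{yx}\in[-1,1]$ vanish unless $x$ and $y$ are nearest neighbours, and $(Jf)_x=\sum_yJ_{xy}f_y$. For a field $h\in(\mathbb R^N)^{\mathbb Z^d}$ and a finite set $D$, the Hamiltonian is
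$$
H_D(\sigma)=-\sum_{\{x,y\}\cap D\ne\emptyset}J_{xy}\,\sigma_x\cdot\sigma_y-\sum_{x\in D}h_x\cdot\sigma_x .
$$
For $\beta\in(0,\infty)$, the finite volume Gibbs state $\mu_D^\tau$ fixes $\sigma=\tau$ outside $D$. Inside $D$ it has density proportional to $e^{-\beta H_D}$ with respect to the uniform measure. An infinite volume Gibbs state is a probability measure with these conditional distributions. We write $\|\mu-\nu\|_S$ for the supremum of $|\mu(E)-\nu(E)|$ over events $E$ determined by the spins in $S$.

**Definition 2.1.1.** Let $\eta\ge0$. A configuration $\sigma$ is an *$\eta$-minimizer in $D$* if $H_D(\sigma)\le H_D(\sigma')+\eta$ whenever $\sigma'=\sigma$ outside $D$. A *ground state* is a $0$-minimizer in every finite set.

The local field, the multiplier and the residual force of a configuration are
$$
b_x=(J\sigma)_x+h_x,\qquad \lambda_x(\sigma)=\sigma_x\cdot b_x,\qquad r_x=\lambda_x(\sigma)\sigma_x-b_x .
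$$
Thus $r_x$ is the spherical gradient of the Hamiltonian in $\sigma_x$. The *multiplier operator* $A(\sigma)=\lambda(\sigma)-J$ satisfies
$$
A(\sigma)\sigma=h+r. \tag{2.1}
$$
We say that $\lambda-J\ge a$ *on $D$* if $\langle f,(\lambda-J)f\rangle\ge a\|f\|^2$ for all real $f$ supported in $D$. The inequality then holds for vector-valued $f$ as well. We often use the identity
$$
(s-s')\cdot(\lambda s-\lambda's')=\tfrac12(\lambda+\lambda')|s-s'|^2\qquad\text{for unit vectors }s,s'. \tag{2.2}
$$

The constants $c,C>0$ depend only on $d$ and $\varepsilon$. We assume throughout that $N\ge N_0(d,\varepsilon)$, and we enlarge $N_0$ finitely many times. Put
$$
L_0=\lceil N^{1/100}\rceil .
$$
Every scale $L\ge L_0$ is then as large as we wish and satisfies $N\le L^{100}$. All bounds are uniform in $J$, so in the proofs we centre boxes at the origin.

### 2.2 Deterministic inhomogeneous external field

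**Definition 2.2.1.** The field is *non-degenerate on $\Lambda$* if
$$
\frac\varepsilon2\|f\|\le\Big|\sum_{x\in\Lambda}f_xh_x\Big|\le2\varepsilon\|f\|\qquad\text{for all }f\in\mathbb R^\Lambda .
$$

#### 2.2.1 The spectral gap

In the ferromagnetic spherical model at zero temperature, the constraint reads $\varepsilon^2A^{-2}(x,x)=1$, where $A$ is the lattice Laplacian plus a mass. The mass is positive when $d\le4$, because $\int|k|^{-4}dk$ diverges at the origin. The next lemma shows that this conclusion requires neither translation invariance nor ferromagnetism.

**Lemma 2.2.2.** There is $\gamma=\gamma(d,\varepsilon)\in(0,1/4]$ with the following property. Let $D$ be finite, and suppose that the restriction $A$ of $\lambda-J$ to $\ell^2(D)$ is positive definite with $A^{-2}(x,x)\le16/\varepsilon^2$ for all $x\in D$. Then $A\ge2\gamma$.

For $\varepsilon\le1$ one can take $\gamma=c_d\,\varepsilon^{4/(4-d)}$ if $d\le3$, and $\gamma=\exp(-C_d/\varepsilon^2)$ if $d=4$.

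We fix this $\gamma$, and the rate $m=c_d\sqrt\gamma$ of Lemma A.2. Away from the boundary, the gap survives any boundary condition.

**Theorem 2.2.3.** There is $r_0=r_0(d,\varepsilon)\ge1$ with the following property. Let $\Lambda$ be finite, let $\sigma$ be a configuration, and suppose that $\lambda-J\ge0$ on $\Lambda$. Suppose that the vectors $g_x=\lambda_x\sigma_x-(J\sigma)_x$ satisfy
$$
\Big|\sum_{x\in\Lambda}f_xg_x\Big|\ge\frac\varepsilon4\|f\|\qquad\text{for all }f\in\mathbb R^\Lambda .
$$
Then $\lambda-J\ge\gamma$ on $\Lambda^\circ=\{x:\operatorname{dist}(x,\Lambda^c)>r_0\}$.

Both results are proved in Section 3.1.

#### 2.2.2 Typical configurations

At positive temperature the relevant operator is $\hat A(\sigma)=A(\sigma)+(N-3)/\beta$. It governs the contraction of the Langevin dynamics. In a box that is small compared with $N$, it has a gap with high probability.

**Lemma 2.2.4.** Let $|\Lambda|\le N^{1/20}$ and let $h$ be non-degenerate on $\Lambda$. For all $\beta$, $\tau$ and $D\subset\Lambda$,
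$$
\mu_D^\tau\big(\hat A\ge-\gamma/4\text{ on }D\big)\ge1-e^{-\sqrt N},\qquad
\mu_\Lambda^\tau\big(\hat A\ge3\gamma/4\text{ on }\Lambda^\circ\big)\ge1-e^{-\sqrt N}.
$$

For the proof, see Section 3.2.

### 2.3 Random external field

From now on the $h_x$ are independent centred Gaussian vectors with covariance $(\varepsilon^2/N)I$. Their law is denoted by $\mathbb P$.

We use one standard estimate [DS, Theorem II.13]. Consider an $N\times n$ matrix, $n\le N$, with independent centred Gaussian entries of variance $1/N$. With probability at least $1-2e^{-Nt^2/2}$, all its singular values are within $\sqrt{n/N}+t$ of $1$. Hence
$$
\mathbb P(h\text{ is not non-degenerate on }\Lambda)\le2e^{-N/32}\qquad\text{if }|\Lambda|\le N/16. \tag{2.3}
$$

#### 2.3.1 Stability of the ground state

Let $\Lambda$ be a box of radius $L$. Let $H^0$ be the Hamiltonian in $\Lambda$ with free boundary, in which only the edges inside $\Lambda$ are kept. Let $u$ be a minimizer of $H^0$, and let $A^0=\lambda^0-J$ be its multiplier operator on $\ell^2(\Lambda)$. Since $A^0u=h$ and the spins have unit length,
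$$
H^0(\sigma)-H^0(u)=\tfrac12\langle\sigma-u,A^0(\sigma-u)\rangle. \tag{2.4}
$$
Let $P_x$ be the orthogonal projection onto $u_x^\perp$. The Hessian at $u$ is $\mathcal H=PA^0P$, acting on $\bigoplus_{x\in\Lambda}u_x^\perp$. For $D\subset\Lambda$, let $\mathcal H_D$ be its restriction to the sites of $D$, and let $G_D=\mathcal H_D^{-1}$.

**Lemma 2.3.1.** Let $L\ge L_0$ and $K=\exp(L^{1/8})$. With probability at least $1-K^{-1/5}$, the box $\Lambda$ is *regular*, meaning that:

- (R1) $|h_x|\le K$ for all $x\in\Lambda$;
- (R2) $H^0(\sigma)-H^0(u)\ge\|\sigma-u\|^2/(2K)$ for all $\sigma$;
- (R3) $\|G_D(x,y)\|\le Ke^{-m|x-y|/2}$ for all $D\subset\Lambda$ and $x,y\in D$.

There is no upper bound on $L$ here, so the box may contain many regions in which the field is degenerate. The proof is in Section 3.3.

To reach positive temperatures, we need to control approximate minimizers, even when some of their spins are pinned. Let $\mathcal M_\eta(\Lambda)$ be the set of configurations $\sigma$ for which there are $V\subset\Lambda$ and an $\eta$-minimizer $\tilde\sigma$ in $\Lambda$ such that

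- $\sigma=\tilde\sigma$ on $V$, and
- $\sigma$ is an $\eta$-minimizer in $\Lambda\setminus V$.

This set contains all $\eta$-minimizers in $\Lambda$, and $\mathcal M_\eta(\Lambda)\subset\mathcal M_\eta(\Lambda')$ for $\Lambda'\subset\Lambda$.

**Definition 2.3.2.** The box $B(x,L)$ is *stable* if, for all $\eta\ge0$ and all $\sigma,\sigma'\in\mathcal M_\eta(B(x,L))$,
$$
|\sigma_x-\sigma'_x|\le e^{-mL/10}+e^{L^{1/4}}\sqrt\eta .
$$

Stability depends only on the field in the box.

**Theorem 2.3.3.** A box of radius $L\ge L_0$ is stable with probability at least $1-\exp(-L^{1/10})$.

For the proof, see Section 3.4. Ground states exist by compactness, so the case $\eta=0$ and the Borel–Cantelli lemma give the following.

**Corollary 2.3.4.** Almost surely there is exactly one ground state. Moreover, for every $x$ and all sufficiently large $L$, every $0$-minimizer in $B(x,L)$ is within $e^{-mL/10}$ of the ground state at $x$.

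The rate $m$ does not depend on $N$. For $\varepsilon\le1$, the length $1/m$ is of order $\varepsilon^{-2/(4-d)}$ when $d\le3$, and at most $\exp(C_d/\varepsilon^2)$ when $d=4$. These are the Imry–Ma scales.

#### 2.3.2 Uniqueness of the infinite volume Gibbs state

Given $\beta$, put $L_\beta=\max\{3L_0,\lceil(\log_+\beta)^2\rceil\}$. For $B=B(x,L_\beta)$, define
$$
\Delta_x(\sigma)=\max_{V\subset B\setminus\{x\}}\ \sup_{\tau=\tau'=\sigma\text{ on }V}\big\|\mu_{B\setminus V}^{\tau}-\mu_{B\setminus V}^{\tau'}\big\|_{\{x\}},\qquad
\pi_x=\sup_\tau\mu_B^\tau[\Delta_x].
$$
Thus $\Delta_x(\sigma)$ measures the influence of the boundary of $B$ on its centre after any set of spins has been pinned to the values of $\sigma$. It depends only on the spins and the field in $B$, and $\pi_x$ depends only on the field in $B$.

**Lemma 2.3.5.** For every $\beta\in(0,\infty)$ and every $x$, we have $\mathbb E\pi_x\le\exp(-L_\beta^{1/11})$.

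The proof, in Section 3.5, uses Lemma 2.2.4 when $L_\beta=3L_0$ and Theorem 2.3.3 otherwise. A percolation argument then gives our main result.

**Theorem 2.3.6.** Let $d\in\{2,3,4\}$ and $\varepsilon>0$. There is $N_0=N_0(d,\varepsilon)$ such that for all $N\ge N_0$, all couplings $J$, all $\beta\in(0,\infty)$ and all finite sets $S\subset\Lambda$,
$$
\mathbb E\sup_{\tau,\tau'}\big\|\mu_\Lambda^\tau-\mu_\Lambda^{\tau'}\big\|_S\le6|S|\,e^{-\operatorname{dist}(S,\Lambda^c)/\xi},\qquad \xi=4N^{1/100}+(\log_+\beta)^2 .
$$
For each $\beta$ there is almost surely exactly one infinite volume Gibbs state $\mu^{\beta,h}$. If $F$ and $F'$ are bounded by $1$ and depend on the spins in disjoint finite sets $S$ and $S'$, then
$$
\mathbb E\big|\mu^{\beta,h}[FF']-\mu^{\beta,h}[F]\,\mu^{\beta,h}[F']\big|\le12|S|\,e^{-\operatorname{dist}(S,S')/\xi}.
$$

#### 2.3.3 Triviality of the metastates

Let $\mu_n$ be a finite volume Gibbs state in $B(0,n)$. Its boundary condition may be free, periodic or fixed, and a fixed one may depend measurably on $h$. The Aizenman–Wehr metastate is the conditional law, given $h$, of the second coordinate of a limit in distribution of $(h,\mu_n)$. The Newman–Stein metastates are the empirical measures $M^{-1}\sum_{n\le M}\delta_{\mu_n}$.

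**Corollary 2.3.7.** Under the assumptions of Theorem 2.3.6, $\mu_n\to\mu^{\beta,h}$ almost surely. The Aizenman–Wehr metastate exists along the full sequence and equals $\delta_{\mu^{\beta,h}}$. The Newman–Stein metastates converge to it almost surely.

Both results are proved in Section 3.6.

#### 2.3.4 Summary and remarks

For $d\le4$ and large $N$, the model has a single phase at every temperature, in contrast with the mean-field models of [Ko, KK]. The restriction on the dimension enters through Lemma 2.2.2. That lemma fails for $d\ge5$ and small $\varepsilon$, as the Dirichlet Laplacian of a large box shows.

By conditioning on $J$, the results apply to bounded random couplings that are independent of $h$. The $N$-vector Edwards–Anderson model in a field of strength $\varepsilon$ therefore has no spin glass phase when $d\le4$ and $N\ge N_0(d,\varepsilon)$. Since $N_0$ depends on $\varepsilon$, this does not decide whether a de Almeida–Thouless line exists for fixed $N$ at much weaker fields.

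We do not expect our value of $\xi$ to be optimal.

## 3 Proofs of results

### 3.1 The spectral gap

*Proof of Lemma 2.2.2.* Let $\psi$ be a normalized eigenvector for the lowest eigenvalue $E$ of $A$. We may assume that $E<1/2$. For $t\in(0,1]$, put $M=(A+t)^{-3}$ and $\ell=\lceil t^{-1/2}\rceil$, and take the functions $\chi_z$ of Lemma A.1.

Since $M$ is positive definite, $|M(x,y)|^2\le M(x,x)M(y,y)$. By the Cauchy–Schwarz inequality, every $v$ supported on at most $(2\ell+1)^d$ sites satisfies
$$
\langle v,Mv\rangle\le(2\ell+1)^d\sum_xv_x^2M(x,x).
$$
The spectral measures of the vectors $\chi_z\psi$ add up to a probability measure. By Lemma A.1, its mean is at most $E+C_d\ell^{-2}$. Jensen's inequality gives
$$
(2\ell+1)^d\sum_x\psi_x^2M(x,x)\ge\sum_z\langle\chi_z\psi,M\chi_z\psi\rangle\ge(E+C_d\ell^{-2}+t)^{-3}.
$$
Hence $\sum_x\psi_x^2M(x,x)\ge c_d\,t^{d/2-3}$ for $t\in[E,1]$. Since $A^{-2}=2\int_0^\infty(A+t)^{-3}dt$,
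$$
\frac{16}{\varepsilon^2}\ge\sum_x\psi_x^2A^{-2}(x,x)\ge c_d\int_E^1t^{d/2-3}\,dt .
$$
The integral is of order $E^{d/2-2}$ for $d\le3$ and equals $\log(1/E)$ for $d=4$. The claims follow. $\square$

*Proof of Theorem 2.2.3.* Embed $\mathbb R^N$ in a Euclidean space of dimension greater than $|\Lambda|$. Let $\sigma'$ minimize the free boundary Hamiltonian in $\Lambda$ with field $g$, over unit vectors of this space. By Lemma A.3, its multiplier operator $A'=\lambda'-J$ on $\ell^2(\Lambda)$ satisfies $A'\ge0$ and $A'\sigma'=g$.

If $A'f=0$, then $\sum_xf_xg_x=0$, so $f=0$. Thus $A'$ is invertible, and
$$
1=|\sigma'_x|^2=\Big|\sum_yA'^{-1}(x,y)g_y\Big|^2\ge\frac{\varepsilon^2}{16}A'^{-2}(x,x).
$$
Lemma 2.2.2 gives
$$
A'\ge2\gamma\quad\text{on }\Lambda. \tag{3.1}
$$

Set $\sigma'=0$ outside $\Lambda$, and put $\delta=\sigma-\sigma'$ and $\bar\lambda=(\lambda+\lambda')/2$. On $\Lambda$ we have
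$$
\lambda_x\sigma_x-\lambda'_x\sigma'_x=(J\delta)_x. \tag{3.2}
$$
By (2.2), $\delta_x\cdot(\bar\lambda\delta-J\delta)_x=0$ on $\Lambda$. Since $\bar\lambda-J\ge\gamma$ on $\Lambda$, Lemma A.2 gives $|\delta_z|^2\le Ce^{-m\operatorname{dist}(z,\Lambda^c)}$ for $z\in\Lambda$.

Choose $r_0$ so large that $|\delta|\le\gamma/(2d)$ on $\Lambda^\circ\cup\partial\Lambda^\circ$. For $x\in\Lambda^\circ$, the scalar product of (3.2) with $\sigma'_x$ gives
$$
\lambda_x\,\sigma_x\cdot\sigma'_x\ge\lambda'_x-\gamma>0 .
$$
As $0<\sigma_x\cdot\sigma'_x\le1$, it follows that $\lambda_x\ge\lambda'_x-\gamma$. The result now follows from (3.1). $\square$

### 3.2 Typical configurations

*Proof of Lemma 2.2.4.* We always have $A(\sigma)\ge-4d-2\varepsilon$ on $\Lambda$. So there is $c_0>0$ such that $\hat A\ge1$ on $\Lambda$ whenever $\beta\le c_0N$, and we may assume that $\beta>c_0N$. Put
$$
\tilde A=A(\sigma)+(N-1)/\beta,\qquad\vartheta=N^{-1/10},\qquad\mu=\mu_D^\tau .
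$$
The operator $\tilde A$ has norm at most $C$ on $\ell^2(\Lambda)$, and $\hat A=\tilde A-O(1/N)$.

**Integration by parts.** Fix unit vectors $f\in\mathbb R^D$ and $e\in\mathbb R^N$. Let $\Pi_x$ be the projection onto $\sigma_x^\perp$, and define
$$
X_e=\sum_xf_x(\Pi_xe)\cdot\nabla_x,\qquad Z=\sum_xf_x(\tilde A\sigma-h)_x,\qquad Y=\langle f,\tilde Af\rangle .
$$
The vector field $\Pi_xe$ on the sphere has divergence $-(N-1)\,e\cdot\sigma_x$. By (2.1), every Lipschitz function $F$ therefore satisfies
$$
\mu[X_eF]=\mu[FU_e],\qquad U_e=\beta\,e\cdot Z. \tag{3.3}
$$
Direct differentiation gives
$$
X_eZ=\sum_{x}f_x(\tilde Af)_x\Pi_xe+\sum_xf_x\Big(f_x\,b_x\cdot\Pi_xe+\sum_yJ_{xy}f_y\,\sigma_x\cdot\Pi_ye\Big)\sigma_x .
$$
Consequently, with $e$ running over an orthonormal basis in the second bound,
$$
|X_eU_e|\le C\beta,\qquad\sum_eX_eU_e\le\beta\big((N-1)Y+2d\big). \tag{3.4}
$$

Apply (3.3) to $F=e^{s\,e\cdot Z}$. By the first bound in (3.4), the function $\log\mu[e^{s\,e\cdot Z}]$ has derivative at most $C|s|/\beta$ in absolute value. Hence
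$$
\mu(|e\cdot Z|>\vartheta)\le2e^{-c\beta\vartheta^2}\le2e^{-cN^{4/5}}. \tag{3.5}
$$

**The first claim.** Applying (3.3) to $F^2U_e$ gives
$$
\mu[F^2X_eU_e]=\mu[F^2U_e^2]-2\mu[FU_eX_eF]\ge-\mu[(X_eF)^2].
$$
Sum over a basis and use $\sum_e(X_eF)^2\le\|\nabla F\|^2$. Take $F=W^k$ with $W=(-Y-\vartheta/4)_+$. We have $\|\nabla Y\|\le C$, and $(N-1)Y+2d\le-N\vartheta/8$ where $W>0$. Therefore
$$
\beta N\vartheta\,\mu[W^{2k}]\le Ck^2\mu[W^{2k-2}] .
$$
Iterating, and taking $k=\lceil N^{3/4}\rceil$, we obtain
$$
\mu(Y<-\vartheta/2)\le\Big(\frac{Ck^2}{\beta N\vartheta^3}\Big)^k\le e^{-N^{3/4}} .
$$
The unit sphere of $\mathbb R^D$ has a $c\vartheta$-net with at most $(C/\vartheta)^{|D|}$ points. A union bound shows that $\tilde A\ge-\vartheta$ on $D$ with probability at least $1-\exp(-N^{3/4}/2)$. This proves the first claim.

**The second claim.** Take $D=\Lambda$, and use (3.5) with $f=\mathbf 1_x$ and $e=h_y/|h_y|$. With probability at least $1-e^{-\sqrt N}$, we have both $\tilde A+\vartheta\ge0$ on $\Lambda$ and
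$$
|(\tilde A\sigma-h)_x\cdot h_y|\le2\varepsilon\vartheta\qquad\text{for all }x,y\in\Lambda .
$$
Let $g=(\tilde A+\vartheta)\sigma$, and let $f\in\mathbb R^\Lambda$ be a unit vector. Then
$$
\Big(\sum_xf_xg_x\Big)\cdot\Big(\sum_yf_yh_y\Big)\ge\Big|\sum_yf_yh_y\Big|^2-4\varepsilon\vartheta|\Lambda| .
$$
Since $\vartheta|\Lambda|\le N^{-1/20}$, this implies $|\sum_xf_xg_x|\ge\varepsilon/4$. Theorem 2.2.3 gives $\tilde A+\vartheta\ge\gamma$ on $\Lambda^\circ$, and the second claim follows. $\square$

### 3.3 Regularity of the ground state

*Proof of Lemma 2.3.1.* Write $n=|\Lambda|$. In this proof we set $J=0$ on all edges not contained in $\Lambda$. We extend $u$ by $u_x=h_x/|h_x|$ outside $\Lambda$, so that $u$ is a $0$-minimizer in every finite set.

**Step 1: a change of variables.** Let $\mathcal O$ be the set of fields on $\Lambda$ for which $u$ is unique and $\mathcal H$ is invertible. The minimal energy is a concave function of $h$, and $u$ is unique wherever this function is differentiable. Moreover, $\mathcal H$ is invertible whenever $h$ is a regular value of the map $(\sigma,\lambda)\mapsto\lambda\sigma-J\sigma$. By Sard's theorem, $\mathcal O$ has full measure. By compactness and the implicit function theorem, $\mathcal O$ is open and $u$ is smooth on it, with derivative $G_\Lambda P$.

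For $U\subset\Lambda$ and $s>0$, define $\Psi(h)=h+s\mathbf 1_Uu(h)$ on $\mathcal O$. Replacing $h$ by $\Psi(h)$ increases $H^0(\sigma)-H^0(u)$ by
$$
\frac s2\sum_{x\in U}|\sigma_x-u_x|^2. \tag{3.6}
$$
So $u(h)$ is also the unique minimizer for the field $\Psi(h)$. It follows that $h$ can be recovered from $\Psi(h)$, and $\Psi$ is injective.

The Jacobian of $\Psi$ is $\det(1+sG[U])\ge1$, where $G[U]=(G_\Lambda(x,y))_{x,y\in U}$. Comparing the Gaussian densities at $h$ and $\Psi(h)$ gives
$$
\mathbb E\Big[\det(1+sG[U])\exp\Big(-\frac{Ns}{\varepsilon^2}\sum_{x\in U}(|h_x|+s)\Big)\Big]\le\mathbb P(\Psi(\mathcal O))\le1. \tag{3.7}
$$
Take $U=\Lambda$ and $s=1/K$. By (3.6), every field in $\Psi(\mathcal O)$ satisfies (R2). By (3.7), this set has probability at least $1-CNn/K$. Property (R1) fails with probability at most $Cn/K$.

**Step 2: good sites.** Fix $\ell=\ell(d,\varepsilon)$ so that the error in Lemma A.1 is at most $\gamma\|f\|^2/2$. Call $x\in\Lambda$ *good* if $h$ is non-degenerate on $B(x,r_0+2\ell)$, and *bad* otherwise.

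If $x$ is good, Lemma A.3 and Theorem 2.2.3 give $A^0\ge\gamma$ on $B(x,2\ell)$. If $f$ is supported on good sites, each non-zero function $\chi_zf$ is supported in such a box. By Lemma A.1, $A^0\ge\gamma/2$ on the set of good sites.

Every set $U$ contains at least $c|U|$ sites whose boxes are disjoint. By (2.3), all sites of $U$ are bad with probability at most $e^{-cN|U|}$. Put
$$
\mathcal D(U)=\mathbf 1\{\text{all sites of }U\text{ are bad}\}\,\det(1+G[U]/N).
$$
The exponential moments of $|h_x|$ are bounded uniformly in $N$. So (3.7) with $s=1/N$, and Hölder's inequality with exponents $4,4,2$, give
$$
\mathbb E\,\mathcal D(U)^{1/4}\le e^{C|U|-cN|U|}. \tag{3.8}
$$

**Step 3: a path expansion.** Fix $D\subset\Lambda$. Let $\mathcal G$ and $\mathcal B$ be its good and bad parts, and put $R=G_{\mathcal G}$.

Apply Lemma A.2 in $\mathcal G$ with $z=x$ to $v=R(\cdot,y)w$, extended by zero. Since $v$ is tangent, $v_{x'}\cdot(A^0v)_{x'}=\mathbf 1_{x'=y}\,v_y\cdot w$ for $x'\in\mathcal G$. Thus $\frac\gamma8\|\varphi v\|^2\le\varphi_y\|\varphi v\||w|$, which gives
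$$
\|R(x,y)\|\le Ce^{-m|x-y|}.
$$
The Schur complement $\Sigma=\mathcal H_{\mathcal B}-\mathcal H_{\mathcal B\mathcal G}R\,\mathcal H_{\mathcal G\mathcal B}$ obeys the same bound for $x\ne y$, and
$$
G_D=R+(\mathbf 1_{\mathcal B}-R\,\mathcal H_{\mathcal G\mathcal B})\,\Sigma^{-1}\,(\mathbf 1_{\mathcal B}-\mathcal H_{\mathcal B\mathcal G}R). \tag{3.9}
$$
For distinct $x,y\in\mathcal B$, block inversion gives
$$
\Sigma^{-1}(x,y)=-\Sigma^{-1}(x,x)\sum_{z\ne x}\Sigma(x,z)\,(\Sigma_{\mathcal B\setminus\{x\}})^{-1}(z,y).
$$
Iterating this identity writes $\Sigma^{-1}(x,y)$ as a sum over sequences $x=\omega_0,\dots,\omega_k=y$ of distinct bad sites. The terms are
$$
(-1)^k\,g_0\,\Sigma(\omega_0,\omega_1)\,g_1\cdots\Sigma(\omega_{k-1},\omega_k)\,g_k,\qquad g_i=G_{D\setminus\{\omega_0,\dots,\omega_{i-1}\}}(\omega_i,\omega_i).
$$

We now bound the product of the $g_i$ by a single determinant. The quantity $w\cdot G_D(x,x)w$ is the maximum of $2w\cdot v_x-\langle v,\mathcal Hv\rangle$ over tangent fields $v$ supported in $D$. It therefore increases with $D$, so
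$$
0\le g_i\le\hat g_i:=G_{\Lambda\setminus\{\omega_0,\dots,\omega_{i-1}\}}(\omega_i,\omega_i).
$$
Let $U=\{\omega_0,\dots,\omega_k\}$. By block inversion, the $\hat g_i$ are the successive Schur complements of $G[U]$. A Schur complement is a partial minimum of the quadratic form. Hence the successive Schur complements of $1+G[U]/N$ are at least $1+\hat g_i/N$. The determinant is the product of their determinants, so
$$
\prod_{i=0}^k\|g_i\|\le N^{k+1}\prod_{i=0}^k\det(1+\hat g_i/N)\le N^{k+1}\det(1+G[U]/N).
$$

Insert these bounds into (3.9). For all $D\subset\Lambda$ and $x,y\in D$, we obtain
$$
\|G_D(x,y)\|\le Ce^{-m|x-y|}+\sum_{k\ge0}\ \sum_{\omega_0,\dots,\omega_k}(CN)^{k+1}\,\mathcal D(\{\omega_0,\dots,\omega_k\})\,e^{-m|\omega|}.
$$
Here the $\omega_i$ are distinct sites of $\Lambda$, and $|\omega|=|x-\omega_0|+|\omega_0-\omega_1|+\dots+|\omega_k-y|$. The right side does not depend on $D$.

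**Step 4: fractional moments.** Take fourth roots term by term, and use (3.8) and $|\omega|\ge|x-y|$. This gives
$$
\mathbb E\max_D\|G_D(x,y)\|^{1/4}\le Ce^{-m|x-y|/8}\Big(1+\sum_{k\ge0}(CN^{1/4}e^{-cN})^{k+1}\Big)\le Ce^{-m|x-y|/8}.
$$
By Markov's inequality, (R3) fails with probability at most $Cn^2K^{-1/4}$. Since $N$ and $n$ are at most polynomial in $L$, the total failure probability is at most $K^{-1/5}$. $\square$

### 3.4 Stability by induction on the scale

*Proof of Theorem 2.3.3.* Let $\Lambda=B(0,L)$ and $n=|\Lambda|$, and let $u$ be the free boundary minimizer. The inequality defining stability is trivial unless
$$
\sqrt\eta\le2e^{-L^{1/4}}, \tag{3.10}
$$
so we assume this. Let $\sigma\in\mathcal M_\eta(\Lambda)$, with associated $V$ and $\tilde\sigma$. Put $\delta=\sigma-u$ and $\tilde\delta=\tilde\sigma-u$. It suffices to bound $|\delta_0|$ by half of the right side in Definition 2.3.2.

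**Initial scales.** Let $L_0\le L<20L_0$, so that $n\le N/16$. Suppose that $h$ is non-degenerate on $\Lambda$. By (2.3), this has the required probability.

As in (3.1), $A^0\ge2\gamma$ on $\Lambda$. Set $u=0$ outside $\Lambda$. Let $\zeta$ be any $\eta$-minimizer in a set $D\subset\Lambda$, and put $\bar\lambda=(\lambda(\zeta)+\lambda^0)/2$. By Lemma A.3 and (3.10), $\bar\lambda-J\ge\gamma/2$ on $D$, and the residual of $\zeta$ satisfies $|r_x|\le C\sqrt\eta$. By (2.1) and (2.2),
$$
(\zeta-u)_x\cdot\big((\bar\lambda-J)(\zeta-u)\big)_x=(\zeta-u)_x\cdot r_x\qquad\text{for }x\in D .
$$
Lemma A.2 and the Cauchy–Schwarz inequality now give, for $z\in D$,
$$
|\zeta_z-u_z|^2\le C\eta+C\sum_{y\in\partial D}e^{-2m|y-z|}|\zeta_y-u_y|^2 .
$$
For $\zeta=\tilde\sigma$ and $D=\Lambda$, this yields $|\tilde\delta_z|^2\le C(\eta+e^{-m(L-|z|)})$. In particular, this bounds $\delta$ on $V$. Applying the inequality again with $\zeta=\sigma$ and $D=\Lambda\setminus V$ yields $|\delta_0|^2\le C(\eta+e^{-mL})$. Hence $\Lambda$ is stable.

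**The induction step.** Let $L\ge20L_0$ and $\ell=\lfloor L/20\rfloor$. Consider the two shells $\{|x|=R\}$ with $R=\lfloor0.6L\rfloor$ and $R=\lfloor0.9L\rfloor$. Boxes of radius $\ell$ centred on different shells are disjoint, and all of them lie in $B(0,L-1)$.

We claim that $\Lambda$ is stable if it is regular and, for one of the two shells, all boxes of radius $\ell$ centred on it are stable. By independence, the induction hypothesis and Lemma 2.3.1, this event fails with probability at most
$$
\big(ne^{-\ell^{1/10}}\big)^2+e^{-L^{1/8}/5}\le e^{-L^{1/10}} .
$$
It remains to prove the claim. Fix such a shell, of radius $R$, and put $Q=B(0,R-1)$.

*A rough bound.* The configuration $u$ is a $0$-minimizer in $B(0,L-1)$. So stability of the small boxes and (3.10) give
$$
|\delta|,|\tilde\delta|\le\rho_0:=e^{-L^{1/4}/2}\quad\text{on }\partial Q .
$$
Suppose that $\zeta$ is an $\eta$-minimizer in $D\subset Q$, with $|\zeta-u|\le\rho$ on $\partial D$. Consider the configuration equal to $\zeta$ on $D$ and to $u$ elsewhere. Its energy $H^0$ exceeds $H^0(u)$ by at most $\eta+4dn\rho$. By (R2),
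$$
|\zeta-u|^2\le2K(\eta+4dn\rho)\quad\text{on }D .
$$
Apply this to $\tilde\sigma$ in $Q$, and then to $\sigma$ in $Q\setminus V$. Since $Kn=\exp(o(L^{1/4}))$, we get $|\tilde\delta|\le\rho_0^{1/3}$ and $|\delta|\le\rho_1:=\rho_0^{1/9}$ on $Q\cup\partial Q$.

*Linearization.* Let $(\zeta,D)$ be either $(\tilde\sigma,Q)$ or $(\sigma,Q\setminus V)$. Put $a_x=|\zeta_x-u_x|$ and $v_x=P_x\zeta_x$. Then $\zeta_x-u_x=v_x-\frac12a_x^2u_x$, and $a_x\le2|v_x|$ on $Q\cup\partial Q$.

Subtracting the equations (2.1) for $\zeta$ and $u$ gives, for $x\in D$,
$$
(\lambda_x(\zeta)-\lambda^0_x)\zeta_x+(A^0(\zeta-u))_x=r_x .
$$
Let $a_x^*$ be the maximum of $a$ over $x$ and its neighbours. By (R1) and Lemma A.3, $|\lambda_x(\zeta)-\lambda_x^0|\le CKa_x^*$ and $|r_x|\le CK\sqrt\eta$. Applying $P_x$, we find
$$
(\mathcal H_Dv)_x=\sum_{y\in\partial D}J_{xy}P_xv_y+O\big(K\sqrt\eta+K\rho_1a_x^*\big).
$$
By (R3), for $x\in D$,
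$$
a_x\le CK^2\sum_{y\in D\cup\partial D}e^{-m|x-y|/2}\big(\sqrt\eta+\rho_1a_y+\mathbf 1_{\partial D}(y)\,a_y\big).
$$

Introduce the weight $w_x=\sqrt\eta+e^{-m(R-|x|)/4}$, which satisfies $\sum_ye^{-m|x-y|/2}w_y\le Cw_x$. Since $CK^2\rho_1\le1/2$, the last inequality implies
$$
\max_D\frac aw\le CK^2\Big(1+\max_{\partial D}\frac aw\Big).
$$
On $\partial Q$ we have $w\ge1$. So the first choice of $(\zeta,D)$ gives $|\tilde\delta|\le CK^2w$ on $Q$. The second then gives $|\delta|\le CK^4w$ on $Q$. In particular,
$$
|\delta_0|\le CK^4\big(\sqrt\eta+e^{-mR/4}\big).
$$
As $R\ge0.6L-1$ and $K=\exp(L^{1/8})$, the box is stable. $\square$

### 3.5 Local mixing at all temperatures

*Proof of Lemma 2.3.5.* Take $x=0$, and write $L=L_\beta$, $\Lambda=B(0,L)$ and $n=|\Lambda|$.

#### Case 1: $L=3L_0$

Here $\beta\le e^{\sqrt L}$ and $n\le N^{1/20}$. By (2.3), we may assume that $h$ is non-degenerate on $\Lambda$.

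Fix a configuration $\zeta$, a set $V\subset\Lambda\setminus\{0\}$, and a configuration $\tau'$ equal to $\zeta$ on $V$. Put $D=\Lambda\setminus V$, and let
$$
p_V(\zeta)=1-\mu_D^\zeta\big(\hat A\ge3\gamma/4\text{ on }\Lambda^\circ\big).
$$
Both $\mu_D^\zeta$ and $\mu_D^{\tau'}$ are invariant for the Langevin dynamics with the corresponding boundary condition. In Itô form, with $\tilde A$ and $\Pi_x$ as in Section 3.2, the dynamics is
$$
d\sigma_x=-(\tilde A(\sigma)\sigma-h)_x\,dt+\sqrt{2/\beta}\;\Pi_x\,dW_x,\qquad x\in D .
$$
Run stationary solutions $\sigma$ and $\sigma'$ for the two measures, driven by the same Brownian motions. Let $\mathbf E$ denote expectation for this coupling, and put $\delta=\sigma-\sigma'$.

The squared Hilbert–Schmidt norm of $\Pi_x-\Pi'_x$ is $2-2(\sigma_x\cdot\sigma'_x)^2\le2|\delta_x|^2$. Itô's formula and (2.2) give
$$
\frac d{dt}\mathbf E|\delta_x|^2\le-2\,\mathbf E\big[\delta_x\cdot(\bar A\delta)_x\big],\qquad\bar A=\tfrac12\big(\hat A(\sigma)+\hat A(\sigma')\big).
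$$
By the first claim of Lemma 2.2.4, applied to $\sigma'$, at each time we have $\bar A\ge\gamma/4$ on $\Lambda^\circ\setminus V$, except with probability $p_V(\zeta)+e^{-\sqrt N}$. On the exceptional event we still have $\delta_x\cdot(\bar A\delta)_x\ge-C$. Also, $\delta=0$ on $V$.

Let $F(t)=\mathbf E\sum_{x\in\Lambda^\circ\setminus V}e^{-2m|x|}|\delta_x|^2$. Lemma A.2 gives
$$
F'\le-\frac\gamma4F+C\big(e^{-mL}+p_V(\zeta)+e^{-\sqrt N}\big).
$$
For large $t$, the pair $(\sigma,\sigma')$ is therefore a coupling of the two measures in which $\mathbf E|\delta_y|^2$ is at most $C$ times the last bracket, for every neighbour $y$ of $0$.

Given the other spins, $\sigma_0$ has density proportional to $e^{\beta b_0\cdot\sigma_0}$. Two such laws are within $2\beta|b_0-b_0'|$ in total variation. By the triangle inequality,
$$
\Delta_0(\zeta)\le C\beta\Big(e^{-mL}+e^{-\sqrt N}+\sum_Vp_V(\zeta)\Big)^{1/2}.
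$$
The Gibbs property and the second claim of Lemma 2.2.4 give $\mu_\Lambda^\tau[p_V]\le e^{-\sqrt N}$ for all $\tau$ and $V$. There are at most $2^n$ sets $V$, so Jensen's inequality yields $\pi_0\le e^{-mL/4}$. Together with (2.3), this proves the claim.

#### Case 2: $L=\lceil(\log\beta)^2\rceil>3L_0$

The quantities $N$, $n$, $K=\exp(L^{1/8})$ and $e^{L^{1/4}}$ are now all $\beta^{o(1)}$, while $e^{-cL}\le\beta^{-2}$. These estimates are uniform as $N_0\to\infty$.

Suppose that $\Lambda$ is regular and that the boxes $B(y,\lfloor L/3\rfloor)$ with $|y|\le L/2+1$ are all stable. By Lemma 2.3.1 and Theorem 2.3.3, this fails with probability at most $\frac12\exp(-L^{1/11})$. Since $\beta^{-0.1}\le\frac12\exp(-L^{1/11})$, it suffices to show that $\pi_0\le\beta^{-0.1}$ on this event.

**Concentration near $u$.** Put $\eta=\beta^{-0.9}$. Moving each spin in $D\subset\Lambda$ by at most $1/\beta$ changes $\beta H_D$ by at most $n(2d+K)$. A spherical cap of radius $1/\beta$ has uniform measure at least $(3\beta)^{-N}$. Restricting the partition function to such caps around a minimizer gives, for all $D\subset\Lambda$ and $\tau$,
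$$
\mu_D^\tau(\sigma\text{ is not an }\eta\text{-minimizer in }D)\le e^{-\beta\eta+n(2d+K)}(3\beta)^{Nn}\le\beta^{-1}. \tag{3.11}
$$
It is therefore enough to prove that $\Delta_0(\tilde\sigma)\le C\beta^{-0.15}$ for every $\eta$-minimizer $\tilde\sigma$ in $\Lambda$.

Fix such a $\tilde\sigma$, a set $V\subset\Lambda\setminus\{0\}$, and a configuration $\tau$ equal to $\tilde\sigma$ on $V$. By (3.11), a sample from $\mu_{\Lambda\setminus V}^\tau$ lies in $\mathcal M_\eta(\Lambda)$ with probability at least $1-1/\beta$. Stability of the small boxes then gives $|\sigma_y-u_y|\le\beta^{-0.44}$ for all $|y|\le L/2+1$.

Let $Q=B(0,\lfloor L/2\rfloor)$ and $D=Q\setminus V$, and write $v_y=P_y\sigma_y$. Let $\Omega$ be the event that $|v_y|\le\beta^{-0.4}$ and $\sigma_y\cdot u_y>0$ for all $y\in D$. By the Gibbs property, the marginal of $\mu_{\Lambda\setminus V}^\tau$ on $D$ is within $1/\beta$ of a mixture of measures $\mu_D^\zeta(\,\cdot\mid\Omega)$, where
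$$
\zeta=\tilde\sigma\text{ on }V,\qquad|\zeta-u|\le\beta^{-0.44}\text{ on }\partial D. \tag{3.12}
$$

**Gaussian approximation.** Use $(v_y)_{y\in D}$ as coordinates on $\Omega$, and put $v_y=P_y\zeta_y$ on $\partial D$. By (2.4) and (R1),
$$
\beta H_D=\frac\beta2\langle v,\mathcal Hv\rangle+\text{const}(\zeta)+O(Kn\beta^{-0.2})\quad\text{on }\Omega .
$$
In these coordinates the surface measure has density $\prod_y(1-|v_y|^2)^{-1/2}=1+O(n\beta^{-0.8})$.

The quadratic term defines a Gaussian measure $\Gamma^\zeta$ with covariance $G_D/\beta$ and mean
$$
\alpha^\zeta_y=\sum_{z\in D}\ \sum_{z'\in\partial D}G_D(y,z)\,J_{zz'}P_zP_{z'}\zeta_{z'} .
$$
By (R3), $|\alpha_y^\zeta|\le CK\beta^{-0.44}$, and the trace of the covariance is at most $nNK/\beta$. Chebyshev's inequality shows that $\Gamma^\zeta$ gives mass at most $\beta^{-0.2+o(1)}$ to the set where $\max_y|v_y|>\beta^{-0.4}$. Consequently, the law of $v$ under $\mu_D^\zeta(\,\cdot\mid\Omega)$ is within $\beta^{-0.15}$ of $\Gamma^\zeta$ in total variation.

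Now let $\zeta$ and $\zeta'$ both satisfy (3.12). On $\partial D$ they can differ only at sites of $\partial Q$. So (R3) gives
$$
|\alpha_0^\zeta-\alpha_0^{\zeta'}|\le CKne^{-mL/4}.
$$
The marginals of $\Gamma^\zeta$ and $\Gamma^{\zeta'}$ at $0$ have the same covariance, which is at least $1/(\beta\|\mathcal H\|)\ge c/(\beta K)$. Their total variation distance is therefore at most $C\sqrt{\beta K}\,Kne^{-mL/4}\le1/\beta$.

All the measures in the mixtures thus have marginals at $0$ within $C\beta^{-0.15}$ of one another, whatever $\tau$ is. This proves that $\Delta_0(\tilde\sigma)\le C\beta^{-0.15}$. $\square$

### 3.6 Disagreement percolation and the metastates

*Proof of Theorem 2.3.6.* Write $L=L_\beta$ and $s=\exp(-\frac12L^{1/11})$, so that $\mathbb E\pi_x\le s^2$. Fix $h$, $\tau$ and $\tau'$.

**The coupling.** We construct $\sigma\sim\mu_\Lambda^\tau$ and $\sigma'\sim\mu_\Lambda^{\tau'}$ by revealing sites one at a time. At each stage, let $X$ be the union of $\Lambda^c$ and the revealed sites at which the two configurations differ.

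If some unrevealed site has distance exactly $L+1$ from $X$, choose the first such site $x$ in a fixed order. Sample $(\sigma_x,\sigma'_x)$ from a maximal coupling of the two conditional laws, each given the revealed spins of its own configuration.

At this moment $B=B(x,L)$ lies in $\Lambda$, and the two configurations agree on the set $V$ of revealed sites in $B$. Both conditional laws are mixtures of marginals of measures $\mu_{B\setminus V}^\zeta$ with $\zeta=\sigma$ on $V$. So the conditional probability $q_x$ of a disagreement at $x$ satisfies $q_x\le\Delta_x(\sigma)$, however $\sigma$ is completed.

When no such site is left, let $W$ be the set of unrevealed sites at distance greater than $L$ from $X$. These sites have distance at least $L+2$ from $X$. Hence every site of $\partial W$ has been revealed and is a site of agreement. We sample the two configurations identically on $W$, and then complete them using their conditional laws. In the resulting coupling, $\sigma_z\ne\sigma'_z$ implies $\operatorname{dist}(z,X)\le L$.

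**Chains of disagreements.** Each revealed site of $X$ is at distance $L+1$ from an earlier element of $X$, and at distance greater than $L$ from all earlier elements. Put $k=\lfloor\operatorname{dist}(z,\Lambda^c)/(L+1)\rfloor$ and suppose that $k\ge1$.

If $\sigma_z\ne\sigma_z'$, then there are revealed sites $x_1,\dots,x_k\in X$ with $|x_1-z|\le L$ and $|x_{i+1}-x_i|=L+1$. Their mutual distances exceed $L$, and the boxes $B(x_i,L)$ lie in $\Lambda$. There are at most $(2L+3)^{dk}$ possible sequences. Fix one, and let $U$ be its set of sites.

If $U\subset X$, then some $U'\subset U$ with $|U'|\ge k/2$ satisfies one of the following two conditions.

1. Every $x\in U'$ is revealed with $q_x\le s$ and is a site of disagreement. By successive conditioning, this has probability at most $s^{k/2}$.

2. Every $x\in U'$ has $\Delta_x(\sigma)>s$. A box of radius $2L+1$ contains at most $4^d$ sites of $U$. So we can choose $U''\subset U'$ with mutual distances greater than $2L+1$ and $|U''|\ge k/(2\cdot4^d)$. The boxes $B(x,L)$, $x\in U''$, are disjoint and not adjacent. By the Gibbs property and Markov's inequality, the probability is at most $\prod_{x\in U''}(\pi_x/s)$.

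These bounds do not depend on $\tau$ and $\tau'$. The variables $\pi_x$, $x\in U''$, are independent. Therefore
$$
\mathbb E\sup_{\tau,\tau'}\operatorname{Prob}(\sigma_z\ne\sigma'_z)\le2\Big(2(2L+3)^d\,s^{1/(2\cdot4^d)}\Big)^k\le2e^{-k}.
$$
The bound $2e^{-k}$ is trivial for $k=0$. Summing over $z\in S$, and using $L+1\le\xi$ and $2e<6$, proves the first claim.

**Uniqueness and correlations.** By the Gibbs property, $\sup_{\tau,\tau'}\|\mu_{B(0,n)}^\tau-\mu_{B(0,n)}^{\tau'}\|_S$ is non-increasing in $n$ once $S\subset B(0,n)$. Its expectation tends to zero, so it tends to zero almost surely, simultaneously for all finite $S$. Gibbs states exist by compactness, and each is a mixture of the measures $\mu_{B(0,n)}^\tau$. This proves uniqueness.

For the covariance bound, condition on the spins outside $\Lambda=\{x:\operatorname{dist}(x,S)<\operatorname{dist}(S,S')\}$. The conditional expectation of $F$ differs from $\mu^{\beta,h}[F]$ by at most $2\sup_{\tau,\tau'}\|\mu_\Lambda^\tau-\mu_\Lambda^{\tau'}\|_S$, and $F'$ is determined by the conditioning. $\square$

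*Proof of Corollary 2.3.7.* For each of the boundary conditions considered, the marginal of $\mu_n$ on $B(0,n-1)$ is a mixture of the marginals of the measures $\mu_{B(0,n-1)}^\tau$. The preceding proof shows that $\mu_n\to\mu^{\beta,h}$ almost surely. Hence $(h,\mu_n)\to(h,\mu^{\beta,h})$ in distribution, and the Cesàro averages of $\delta_{\mu_n}$ converge almost surely to $\delta_{\mu^{\beta,h}}$. $\square$

## A Appendix

**Lemma A.1 (localization).** For every integer $\ell\ge1$ there are functions $\chi_z$, $z\in\mathbb Z^d$, supported in $B(z,\ell)$, with $\sum_z\chi_z^2=1$ and the following property. For all $A=\lambda-J$ and all finitely supported $f$,
$$
\Big|\sum_z\langle\chi_zf,A\chi_zf\rangle-\langle f,Af\rangle\Big|\le C_d\,\ell^{-2}\|f\|^2 .
$$

*Proof.* Let $\chi(x)$ be proportional to $\prod_i(\ell+1-|x_i|)_+$, with $\|\chi\|=1$, and put $\chi_z=\chi(\cdot-z)$. The difference in the statement equals
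$$
\sum_{\{x,y\}}J_{xy}f_xf_y\sum_z(\chi_z(x)-\chi_z(y))^2 .
$$
For neighbours $x$ and $y$, the inner sum is at most $C_d\ell^{-2}$. $\square$

**Lemma A.2 (weighted estimate).** Let $m=c_d\sqrt\gamma$ with $c_d>0$ small enough. Suppose that $\lambda-J\ge\gamma/4$ on a finite set $D$. Let $z\in\mathbb Z^d$ and $\varphi_x=e^{-m|x-z|}$. Every vector-valued function $\delta$ satisfies
$$
\sum_{x\in D}\varphi_x^2\,\delta_x\cdot(\lambda\delta-J\delta)_x\ge\frac\gamma8\sum_{x\in D}\varphi_x^2|\delta_x|^2-C\sum_{y\in\partial D}\varphi_y^2|\delta_y|^2 .
$$

*Proof.* Put $f=\mathbf 1_D\varphi\delta$. The left side equals
$$
\langle f,(\lambda-J)f\rangle-\sum_{\{x,y\}\subset D}J_{xy}(\varphi_x-\varphi_y)^2\,\delta_x\cdot\delta_y-\sum_{x\in D,\ y\in\partial D}J_{xy}\varphi_x^2\,\delta_x\cdot\delta_y .
$$
The first term is at least $\gamma\|f\|^2/4$. For neighbours, $(\varphi_x-\varphi_y)^2\le2m^2\varphi_x\varphi_y$, so the second is at most $\gamma\|f\|^2/16$ in absolute value. Since $\varphi_x\le e^m\varphi_y$ for neighbours, the third is at most $\gamma\|f\|^2/16+C\sum_{y\in\partial D}\varphi_y^2|\delta_y|^2$ in absolute value. $\square$

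**Lemma A.3 (approximate minimizers).** Let $\sigma$ be an $\eta$-minimizer in $D$, and suppose that $|h_x|\le M$ on $D$, where $M\ge1$. Then $|r_x|\le C_d\sqrt{M\eta}$ on $D$. If the dimension of the spin space exceeds $|D|$, then also $A(\sigma)\ge-C_d\sqrt{M\eta}$ on $D$.

*Proof.* Optimizing the single spin at $x$ gives $|b_x|-\sigma_x\cdot b_x\le\eta$. Hence $|r_x|^2=|b_x|^2-(\sigma_x\cdot b_x)^2\le2|b_x|\eta$, which proves the first claim.

For the second, choose a unit vector $e$ orthogonal to all $\sigma_x$ with $x\in D$. For a unit vector $f\in\mathbb R^D$, put $\sigma_x^t=\cos(tf_x)\sigma_x+\sin(tf_x)e$. The terms that are odd in $t$ cancel in the following average, and Taylor's formula gives
$$
-\eta\le\tfrac12\big(H_D(\sigma^t)+H_D(\sigma^{-t})\big)-H_D(\sigma)\le\tfrac12t^2\langle f,A(\sigma)f\rangle+C_dMt^4 .
$$
Take $t^2=\sqrt{\eta/M}$ if $\eta>0$, and let $t\to0$ if $\eta=0$. $\square$
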